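# Equidistribution of small subvarieties as currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main application of arithmetic volumes is the equidistribution of points of small height. For small subvarieties of positive dimension, the known theorems describe only their volume measures. We determine the asymptotic behaviour of their integration currents on the product of an abelian variety and a torus, in every dimension and codimension. On an abelian variety, a generic small subvariety is asymptotic to the harmonic form in its cohomology class. On a torus, it is asymptotic to its tropicalization.

## Introduction

Moriwaki proved that the arithmetic volume is continuous in the line bundle and in the metric [Mo1, Mo2], and Yuan bounded it from below by intersection numbers [Yu]. The first use of such estimates is to perturb a metric, produce a small section, and evaluate it on a cycle of small height. For points, this gives the equidistribution theorems of Szpiro–Ullmo–Zhang [SUZ], Bilu [Bi], Chambert-Loir [CL] and Yuan [Yu].

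For a generic sequence $Y_j$ of small subvarieties of dimension $k>0$, the same argument gives the limit of the measures $[Y_j]\wedge c_1(\overline L)^k/\deg Y_j$. See Baker–Ih [BI], Autissier [Au], Yuan [Yu] and Gualdi–Martínez [GM]. These measures record where $Y_j$ lies. The current $[Y_j]$ also records its tangent directions, and it is needed to compute the height of $Y_j$ for any other metric.

The measures do not determine the currents. On an abelian threefold, write the flat Kähler form as $\omega=e_1+e_2+e_3$ with $e_a=\sqrt{-1}\,dz_a\wedge d\bar z_a$, in coordinates such that some character $\chi\ne1$ depends only on $z_1$. For small $\epsilon$, the form
$$S=\omega^2+\epsilon\,(\operatorname{Re}\chi)\,e_1\wedge(e_2-e_3)$$
is positive, closed and cohomologous to $\omega^2$, and $S\wedge\omega=\omega^3$. The theorems above do not exclude a multiple of $S$ as a limit of small curves. Our purpose is to determine all such limits.

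Let $K\subset\mathbb C$ be a number field and $A$ an abelian variety of dimension $g\ge0$ over $K$. Set
$$G=A\times\mathbb G_m^r,\qquad X=A\times\mathbb P^r,\qquad n=g+r.$$
Let $\overline L_A$ be a symmetric ample line bundle on $A$ with its canonical adelic metric. Let $\overline L$ be the sum, on $X$, of $\overline L_A$ and of $\mathcal O(1)$ with the Weil metric. For an effective $k$-cycle $Y$ on $G$, put
$$\deg Y=L^k\cdot Y,\qquad \hat h(Y)=\overline L^{k+1}\cdot Y/\deg Y .$$
Let $G_0$ be the maximal compact subgroup of $G(\mathbb C)$, and let $\varphi(a,t)=(2a,t^4)$. We shall see in Proposition 3.2 that the limit
$$Y^{\rm can}=\lim_{m\to\infty}4^{-m(n-k)}(\varphi^m)^*[Y]$$
exists, is invariant under $G_0$, and depends only on cohomological data of $Y$. For $r=0$ it is the harmonic form in the class of $Y$. For $g=0$ it is the tropical current of $Y$, by Babaee [Ba].

**Theorem A.** *Let $\{Y_j\}$ be a generic sequence of effective $k$-cycles on $G$ with $\hat h(Y_j)\to0$. Then*
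$$\frac{[Y_j]-Y_j^{\rm can}}{\deg Y_j}\longrightarrow 0$$
*in the sense of currents on $X(\mathbb C)$.*

In particular, every limit of $[Y_j]/\deg Y_j$ is invariant under $G_0$. Corollary 3.3 lists all the limits which occur. Corollary 3.4 gives an asymptotic formula for the height of $Y_j$ with respect to any semipositive archimedean metric on $L$.

For invariant test forms there is an effective statement, with no genericity assumption.

**Theorem B.** *Let $\Phi$ be a smooth, compactly supported, $G_0$-invariant $2k$-form on $G(\mathbb C)$. There is a constant $C$ such that every effective $k$-cycle $Y$ on $G$ satisfies*
$$\bigl|\langle [Y]-Y^{\rm can},\Phi\rangle\bigr|\le C\,\deg Y\cdot\hat h(Y)^{1/2}.$$

The proof of Theorem A has an arithmetic half and an analytic half. Heights only see products of curvature forms, and on a general abelian variety these are just the powers of $\omega$. We therefore pass to $Y_h\times Y_j$. There, a power of the curvature of the Poincaré bundle computes the sum of the squares of all the tangential components at once. On a torus, heights only see measures which concentrate on $G_0$. We prove a rigidity theorem which recovers the whole current from those measures.

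Several ingredients come from earlier work. Lemma 1.2 is the variational principle of [SUZ, Au, Yu]. The use of self-products and of the difference map goes back to Ullmo [Ul] and Zhang [Zh2]. For a curve $C$, intersection numbers on $C\times C$ were used by Zhang [Zh3], de Jong [dJ] and Wilms [Wi] to relate its height to archimedean invariants. The description of tropical currents by real symmetric forms is due to Lagerberg [La].

Our method needs the group law. We do not prove an analogue for an arbitrary nef adelic line bundle, for non-split semiabelian varieties (where Kühne [Kü] treated points), or at finite places.

Section 1 contains the arithmetic half of the proof and Section 2 the analytic half. Theorem A and its corollaries are proved in Section 3, and Theorem B in Section 4.

### Conventions and terminology

**1.** A *cycle* is a non-zero effective cycle of pure dimension on $G$ or $G\times G$, defined over $K$. We identify it with its closure in any compactification, and $[Y]$ is the current of integration on $Y(\mathbb C)$. A sequence $\{Y_j\}$ is *generic* if, for each proper closed subset $Z\subset X$, no component of $Y_j$ lies in $Z$ for $j\gg0$. Enlarging $K$ does not affect our statements, so we assume $K\not\subset\mathbb R$. The given complex place is denoted by $\sigma$.

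**2.** Adelic line bundles are those of [Zh1, YZ]. We scale intersection numbers so that $\sigma$ has weight one, and write $\overline{\mathcal O}(f)$ for the trivial bundle with norm $e^{-f}$ at $\sigma$. Thus
$$\overline{\mathcal O}(f)\cdot\overline N_1\cdots\overline N_k\cdot Y=\int f\,[Y]\wedge c_1(\overline N_1)\cdots c_1(\overline N_k).$$
A section is *small* if its norm is at most $1$ at every place. We use two known facts.

(a) Products of nef adelic line bundles are non-negative on cycles. If $\overline N_1,\dots,\overline N_k$ are nef, $\overline D$ is integrable, and $s$ is a small section of $\overline D$ which vanishes identically on no component of $Y$, then the induction formula [CT] gives
$$\overline D\cdot\overline N_1\cdots\overline N_k\cdot Y\ \ge\ \int-\log\|s\|_\sigma\,[Y]\wedge c_1(\overline N_1)\cdots c_1(\overline N_k)\ \ge\ 0 .$$

(b) If $\overline B_1,\overline B_2$ are nef on a projective variety of dimension $N$ and $\overline B_1^{N+1}>(N+1)\overline B_1^N\cdot\overline B_2$, then $\overline B_1-\overline B_2$ has positive arithmetic volume ([Yu, Theorem 2.2], [YZ, Theorem 5.2.2]). Hence some positive multiple of it has a non-zero small section.

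**3.** We put $d^c=\frac{\sqrt{-1}}{2\pi}(\bar\partial-\partial)$. Positive currents are strongly positive. For a closed positive current $S$ and continuous plurisubharmonic functions $u_l$, the product $S\wedge dd^cu_1\cdots dd^cu_i$ is the Bedford–Taylor product. It is continuous under weak convergence of $S$ and locally uniform convergence of the $u_l$ [De, Chapter III].

**4.** We choose linear coordinates on $A(\mathbb C)$ such that $\omega:=c_1(\overline L_A)=\sqrt{-1}\sum dz_a\wedge d\bar z_a$. On the torus we write $t_i=\exp(x_i+\sqrt{-1}\,y_i)$. Then $G(\mathbb C)=G_0\times\mathbb R^r$ and $G_0=\{x=0\}$, and a function $\psi(x)$ has
$$dd^c\psi=\frac1{2\pi}\sum_{i,j}\frac{\partial^2\psi}{\partial x_i\partial x_j}\,dx_i\wedge dy_j .$$
Let $\mu$ be the Haar probability measure on $G_0$. The bundle $\overline L$ is nef, $\overline L^{n+1}=0$, and $c_1(\overline L)^n=(L^n)\,\mu$.

**5.** Let $\mathcal C$ be the set of convex functions on $\mathbb R^r$ which are positively homogeneous of degree one. Let $\mathcal C_{\mathbb Z}\subset\mathcal C$ consist of the functions $\psi_U(x)=\max_{u\in U}\langle u,x\rangle$ with $U\subset\mathbb Z^r$ finite and non-empty. Every element of $\mathcal C$ is a locally uniform limit of positive multiples of elements of $\mathcal C_{\mathbb Z}$.

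Let $S$ be a closed positive current of bidimension $(k,k)$ on $G(\mathbb C)$. For $\pmb\psi=(\psi_1,\dots,\psi_i)\in\mathcal C^i$ and a translation-invariant $(k-i,k-i)$-form $\alpha$ on $A(\mathbb C)$, put
$$S(\alpha,\pmb\psi)=S\wedge\alpha\wedge dd^c\psi_1\wedge\cdots\wedge dd^c\psi_i .$$
We call these the *mixed measures* of $S$, and call them *integral* when all $\psi_l$ lie in $\mathcal C_{\mathbb Z}$. By continuity, the integral mixed measures determine the others.

## 1. Equidistribution of the mixed measures

For a finite set $U\subset\mathbb Z^r$, let $\overline M_U$ be the pull-back of $\mathcal O(1)$, with its Weil metric, under the map $t\mapsto(t^u)_{u\in U}$. We view it on a projective compactification of $G$ dominating $X$ to which all the maps under consideration extend. It is nef, and its curvature on $G(\mathbb C)$ is $dd^c\psi_U$. All our metrics are continuous, so products of their curvatures on a cycle put no mass on the boundary.

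On $X\times X$ we use $\overline L^{(2)}=p_1^*\overline L+p_2^*\overline L$. A nef bundle $\overline N$ on a compactification of $G$ is called *$c$-dominated* if $c\overline L-\overline N$ is the sum of a nef bundle and of a bundle having a small section without zeros on $G$. The same word is used on $G\times G$, with $\overline L^{(2)}$ in place of $\overline L$.

**Lemma 1.1.**

1. *If $\overline N_0,\dots,\overline N_k$ are $c$-dominated and $Y$ is a $k$-cycle, then*
$$N_1\cdots N_k\cdot Y\le c^k\,L^k\cdot Y,\qquad \overline N_0\cdots\overline N_k\cdot Y\le c^{k+1}\,\overline L^{k+1}\cdot Y .$$
*The same holds on $G\times G$.*
2. *Let $c\geq1$ be an integer. If an integral translate of $U$ lies in $c$ times the standard simplex, then $\overline M_U$ is $c$-dominated.*
3. *On $G\times G$, the bundles $(p_1\pm p_2)^*\overline L_A$ are $2$-dominated.*

*Proof.* For (1), replace the factors by $c\overline L$ one at a time, using fact (a) and its geometric counterpart.

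For (2), the translated monomials are small sections of $\mathcal O(c)$, and they generate a subsheaf isomorphic to $M_U$. Its inclusion is a small section of $\mathcal O(c)-\overline M_U$ without zeros on $G$.

Finally, (3) follows from the isometry
$$(p_1+p_2)^*\overline L_A+(p_1-p_2)^*\overline L_A\simeq2p_1^*\overline L_A+2p_2^*\overline L_A.\qquad\square$$

In particular, each integral mixed measure of $[Y]$ has total variation at most $C\deg Y$, where $C$ is independent of $Y$.

**Lemma 1.2.** *Let $F$ be a smooth function on $(X\times X)(\mathbb C)$ with $\int F\,d(\mu\times\mu)=0$, and let $\epsilon>0$. There are a constant $\Lambda$ and a proper closed subset $Z\subset X\times X$ with the following property. For every $2k$-cycle $W$ with no component in $Z$, and all nef bundles $\overline N_1,\dots,\overline N_{2k}$ on a compactification of $G\times G$ dominating $X\times X$,*
$$\Bigl|\int F\,[W]\wedge\prod_l c_1(\overline N_l)\Bigr|\le\epsilon\,N_1\cdots N_{2k}\cdot W+\Lambda\,\overline L^{(2)}\cdot\overline N_1\cdots\overline N_{2k}\cdot W .$$

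*Proof.* We may assume that $F$ is real. Write $\overline{\mathcal O}(F+\epsilon)=\overline A_1-\overline A_2$ with $\overline A_1,\overline A_2$ nef. For a rational number $\lambda>0$, set $\overline B_1=\overline L^{(2)}+\lambda\overline A_1$ and $\overline B_2=\lambda\overline A_2$. Since $(\overline L^{(2)})^{2n+1}=0$, we have
$$\overline B_1^{2n+1}-(2n+1)\overline B_1^{2n}\cdot\overline B_2=(2n+1)\,\lambda\epsilon\,(L^{(2)})^{2n}+O(\lambda^2).$$
Fix $\lambda$ for which this is positive. By (b), a multiple of $\overline L^{(2)}+\lambda\overline{\mathcal O}(F+\epsilon)$ has a non-zero small section $s$. If no component of $W$ lies in $\operatorname{div}(s)$, then (a) gives
$$\overline L^{(2)}\cdot\overline N_1\cdots\overline N_{2k}\cdot W+\lambda\int(F+\epsilon)\,[W]\wedge\prod_lc_1(\overline N_l)\ \ge\ 0 .$$
Now repeat the argument with $-F$. $\square$

**Theorem 1.3.** *Let $\{Y_j\}$ be as in Theorem A, and let $f$ be a smooth function on $X(\mathbb C)$ with $\int f\,d\mu=0$. Then, for every integral mixed measure,*
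$$\lim_{j\to\infty}\frac1{\deg Y_j}\int f\,d\bigl([Y_j](\alpha,\pmb\psi)\bigr)=0 .$$

*Proof.* Put $\Psi=dd^c\psi_1\cdots dd^c\psi_i$ and $l=k-i$. For $l$-element subsets $I,J$ of $\{1,\dots,g\}$, define
$$m_{IJ}(Y)=\frac1{\deg Y}\int f\,[Y]\wedge\Psi\wedge\sqrt{-1}^{\,l^2}dz_I\wedge d\bar z_J .$$
These numbers are bounded, and we must show that $m_{IJ}(Y_j)\to0$. After passing to a subsequence, we may assume that they converge to numbers $m_{IJ}$.

On $G\times G$, mark the coordinates of the second factor by a prime. Let $\omega_\pm$ be the curvature of $(p_1\pm p_2)^*\overline L_A$, and set
$$\theta=\tfrac12(\omega_+-\omega_-)=\theta'+\theta'',\qquad \theta'=\sqrt{-1}\sum_a dz_a\wedge d\bar z_a',\quad \theta''=\sqrt{-1}\sum_a dz'_a\wedge d\bar z_a .$$
Let $F(p,q)=f(p)\overline{f(q)}$. Its integral against $\mu\times\mu$ is zero.

**Claim 1.3.1.** *For any two $k$-cycles $Y$ and $Y'$,*
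$$\frac{1}{\deg Y\deg Y'}\int F\,[Y\times Y']\wedge p_1^*\Psi\wedge p_2^*\Psi\wedge\theta^{2l}=(-1)^l(2l)!\sum_{I,J}m_{IJ}(Y)\,\overline{m_{IJ}(Y')} .$$

The currents $[Y]\wedge\Psi$ and $[Y']\wedge\Psi$ have bidimension $(l,l)$. Hence only the term $\binom{2l}{l}\theta'^{\,l}\theta''^{\,l}$ of $\theta^{2l}$ contributes. That term equals
$$(-1)^l(2l)!\sum_{I,J}\bigl(\sqrt{-1}^{\,l^2}dz_I\wedge d\bar z_J\bigr)\wedge\overline{\bigl(\sqrt{-1}^{\,l^2}dz'_I\wedge d\bar z'_J\bigr)},$$
and the claim follows from Fubini's theorem.

**Claim 1.3.2.** *Let $Z\subset X\times X$ be a proper closed subset. For each sufficiently large $h$, no component of $Y_h\times Y_j$ lies in $Z$ when $j\gg0$.*

For large $h$, no component of $Y_h$ lies in the proper closed set $\{p:\{p\}\times X\subset Z\}$. Then, for each geometric component $V$ of $Y_h$, the closed set $\{q:V\times\{q\}\subset Z\}$ is proper. The union of these sets is defined over $K$, so it contains no geometric component of $Y_j$ for $j\gg0$. This proves the claim.

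Now expand $\theta^{2l}$ in $\omega_+$ and $\omega_-$. Then $p_1^*\Psi\wedge p_2^*\Psi\wedge\theta^{2l}$ becomes a fixed linear combination of products of curvatures of dominated nef bundles. Moreover,
$$(L^{(2)})^{2k}\cdot(Y\times Y')=\tbinom{2k}{k}\deg Y\deg Y',$$
$$(\overline L^{(2)})^{2k+1}\cdot(Y\times Y')=\tbinom{2k+1}{k}\bigl(\hat h(Y)+\hat h(Y')\bigr)\deg Y\deg Y' .$$
Fix $\epsilon>0$. By Lemmas 1.1 and 1.2 and the two claims, for $h$ large and then $j$ large,
$$\Bigl|\sum_{I,J}m_{IJ}(Y_h)\,\overline{m_{IJ}(Y_j)}\Bigr|\le C\epsilon+C\Lambda\bigl(\hat h(Y_h)+\hat h(Y_j)\bigr),$$
where $C$ is independent of $\epsilon,h,j$. Let $j\to\infty$, then $h\to\infty$, and finally $\epsilon\to0$. We obtain $\sum_{I,J}|m_{IJ}|^2=0$. $\square$

## 2. Rigidity of currents

Put $\rho=|x|$, the Euclidean norm, and
$$\kappa=dd^c(\rho^2/2),\qquad \gamma=\omega+dd^c\rho,\qquad \gamma_R=\omega+\kappa/R,\qquad v=\sum x_i\,\partial/\partial x_i .$$
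On $\{\rho>0\}$ we have $\rho\,dd^c\rho=\kappa-d\rho\wedge d^c\rho$. So $\gamma$ is smooth and semipositive there, and its kernel is the complex line $\mathbb Cv$. Let $\|\cdot\|_R$ be the supremum norm of a form for the Kähler metric $\gamma_R$. For a closed positive current $S$ of bidimension $(k,k)$ on $G(\mathbb C)$, set
$$M(S)=\int S\wedge\gamma^k,\qquad H(S)=\int\rho\,S\wedge\gamma^k .$$

**Lemma 2.1.** *Assume that $M(S)$ and $H(S)$ are finite. Let $\Phi$ and $\Omega$ be test forms of degrees $2k$ and $2k+1$, supported in $\{\rho<R\}$. Then, with $C$ depending only on $n$,*
$$|\langle S,\Phi\rangle|\le C\,\|\Phi\|_R\,M(S),\qquad |\langle S,\iota_v\Omega\rangle|\le C\,\|\Omega\|_R\,\bigl(M(S)H(S)\bigr)^{1/2}.$$

*Proof.* Let $\rho_R$ be equal to $(R^2+\rho^2)/2R$ for $\rho\le R$, and to $\rho$ elsewhere. It is convex, and $\rho_R-\rho$ has compact support. Stokes' theorem gives
$$\int_{\rho<R}S\wedge\gamma_R^k\le\int S\wedge(\omega+dd^c\rho_R)^k=M(S).\tag{2.1.1}$$
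This implies the first inequality.

For the second, consider a complex $k$-plane $\Pi$ at a point with $0<\rho<R$. Let $e$ be its unit $2k$-vector and $\vartheta$ the angle between $v$ and $\Pi$, both for $\gamma_R$. Only the component of $v$ normal to $\Pi$ contributes to $\iota_v\Omega(e)$, and $|v|^2\le C\rho^2/R\le C\rho$. Hence
$$|\iota_v\Omega(e)|\le C\,\|\Omega\|_R\,\rho^{1/2}\sin\vartheta .$$
On the other hand, $\gamma\ge\gamma_R-R^{-1}d\rho\wedge d^c\rho$. The right side is the pull-back of $\gamma_R$ under the orthogonal projection with kernel $\mathbb Cv$, so $\gamma^k(e)\ge\sin^2\vartheta\cdot\gamma_R^k(e)$. Therefore
$$|\iota_v\Omega(e)|\le C\,\|\Omega\|_R\,\gamma_R^k(e)^{1/2}\bigl(\rho\,\gamma^k(e)\bigr)^{1/2}.$$
By the Cauchy–Schwarz inequality, this extends to positive combinations of planes. Since $v=0$ on $G_0$, integration and (2.1.1) finish the proof. $\square$

A *monomial of weight $(a,b)$* is a form $\Phi=\phi\,dy_J\wedge dx_I\wedge\xi$, where $|J|=a$, $|I|=b$, the form $\xi$ on $A(\mathbb C)$ is translation-invariant, and $\phi$ is a test function. For $R>0$, let $\Phi_R$ be the pull-back of $\Phi$ under the map $(p,x)\mapsto(p,x/R)$ of $G_0\times\mathbb R^r$.

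Suppose that $\Phi$ is supported in $\{\rho<R_0\}$. Then $\Phi_R$ is supported in $\{\rho<R_0R\}$. The forms $dx_i$ and $dy_i$ have length proportional to $R^{1/2}$ for $\gamma_{R_0R}$, so
$$\|\Phi_R\|_{R_0R}\le C_\Phi\,R^{(a-b)/2}.\tag{2.1.2}$$
Since $S$ is closed, Cartan's formula gives
$$R\frac{d}{dR}\langle S,\Phi_R\rangle=-\langle S,\iota_v\,d\Phi_R\rangle .\tag{2.1.3}$$

**Theorem 2.2.** *Let $S$ and $S'$ be closed positive currents of bidimension $(k,k)$ on $G(\mathbb C)$. Suppose that they have the same mixed measures, and that these are supported on $G_0$. Then $S=S'$.*

*Proof.* **Step 1.** *$S$ and $S'$ vanish on monomials of weight $(a,b)$ with $a\ne b$.*

The measure $S\wedge\gamma^k$ is a sum of mixed measures, so $M(S)<\infty$ and $H(S)=0$. By Lemma 2.1 and (2.1.3), $\langle S,\Phi_R\rangle$ is independent of $R$. By Lemma 2.1 and (2.1.2), it is $O(R^{(a-b)/2})$ on $(0,\infty)$. Let $R\to0$ if $a>b$, and $R\to\infty$ if $a<b$. The same argument applies to $S'$.

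**Step 2.** For a real linear form $\ell(x)$, put $s_\ell=d\ell\wedge d^c\ell$. *It suffices to prove that*
$$(S-S')\wedge\alpha\wedge s_{\ell_1}\wedge\cdots\wedge s_{\ell_i}=0\tag{2.2.1}$$
*for all $i$, all $\ell_1,\dots,\ell_i$, and all invariant $(k-i,k-i)$-forms $\alpha$ on $A(\mathbb C)$.*

Write $S-S'=w\,\tau$, where $\tau$ is a positive measure and $w$ is a measurable field of $2k$-vectors of type $(k,k)$. Let $\mathrm{SL}_2(\mathbb R)$ act on the tangent spaces, trivially in the directions of $A$ and simultaneously on all the planes with coordinates $(x_i,y_i)$. Decompose $w=\sum w_{p,q}$ by type in the directions of $A$.

By Step 1, each $w_{p,q}$ is fixed by the diagonal subgroup, almost everywhere. It has type $(k-p,k-q)$ in the toric directions, so it is also an eigenvector for the rotations. These two subgroups generate $\mathrm{SL}_2(\mathbb R)$, which has no non-trivial character. Hence $w$ is $\mathrm{SL}_2(\mathbb R)$-invariant.

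By complete reducibility, an invariant vector is zero if it annihilates all invariant forms. By the first fundamental theorem of invariant theory for $\mathrm{SL}_2$ [We], the invariant forms in the $dx_i,dy_i$ are generated by the forms $dx_i\wedge dy_j+dx_j\wedge dy_i$. These have the same span as the $s_\ell$. This proves the assertion of Step 2.

For $i=0$, (2.2.1) is part of the hypothesis. For $i\ge1$, Lemma 2.1 shows that the measure in (2.2.1) has mass $O(R^i)$ on $\{\rho<R\}$. So it has no mass on $G_0$, and we may work on $\{\rho>0\}$.

**Step 3.** Let $i\ge1$. Let $\alpha$ be positive, and let $\psi_2,\dots,\psi_i\in\mathcal C$ be smooth outside the origin. Put
$$S_1=S\wedge\alpha\wedge dd^c\psi_2\wedge\cdots\wedge dd^c\psi_i ,$$
and define $S_1'$ in the same way. These are closed positive currents of bidimension $(1,1)$. *It suffices to prove that $S_1=S_1'$ on $\{\rho>0\}$.*

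Fix a point with $x\ne0$. Up to a scalar, a non-zero product $s_{\ell_1}\cdots s_{\ell_i}$ depends only on the span of $\ell_1,\dots,\ell_i$. So we may assume that $\ell_2,\dots,\ell_i$ vanish at $x$. If $\ell(x)=0$, then $s_\ell=\rho\,dd^c(\ell^2/2\rho)$ at our point. Moreover, $\ell^2/2\rho+c\rho$ belongs to $\mathcal C$ for large $c$.

Thus, at our point, the forms $s_\ell\wedge dd^c\psi_2\cdots dd^c\psi_i$ span the space generated by the products $s_{\ell_1}\cdots s_{\ell_i}$. They take values in this space everywhere on $\{\rho>0\}$, so finitely many of them generate it near our point, with smooth coefficients. Since positive forms $\alpha$ span all invariant forms of their bidegree, the assertion follows.

**Step 4.** *The restriction of $S_1$ to $\{\rho>0\}$ is determined by the mixed measures of $S$.*

The measure $S_1\wedge\gamma$ is a sum of mixed measures, so it vanishes on $\{\rho>0\}$. There $S_1$ is therefore directed by the lines $\mathbb Cv$, and it is determined by the positive measure $\tau_1=S_1\wedge\kappa$.

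Write $x=\rho u$ with $|u|=1$. On the complex line in the direction $u$, use the coordinate $\rho+\sqrt{-1}\,s$. On this line $d^c\rho=ds/2\pi$, $\kappa=d\rho\wedge ds/2\pi$ and $dd^c\rho=0$. Hence, for every test function $\phi$ on $\{\rho>0\}$,
$$0=\langle S_1,d(\phi\,d^c\rho)\rangle=\int\frac{\partial\phi}{\partial\rho}\,d\tau_1 .$$
It follows that $\tau_1=d\rho\otimes\nu$ for a finite measure $\nu$ on $G_0\times\{|u|=1\}$.

Let $\psi\in\mathcal C$ and $f\in C^\infty(G_0)$, and regard $f$ as a function on $G(\mathbb C)$ independent of $x$. Choose a test function $\eta$ on $\mathbb R$ equal to $1$ near $0$, and put $\eta_\epsilon=\eta(\rho/\epsilon)$. The mixed measure $S_1\wedge dd^c\psi$ is supported on $G_0$, and $\psi$ vanishes on $G_0$. Therefore
$$\begin{aligned}\int f\,S_1\wedge dd^c\psi&=\int\psi\,S_1\wedge dd^c(f\eta_\epsilon)\\&=\iint\rho\,\psi(u)\Bigl(f\,\eta_\epsilon''+\eta_\epsilon\frac{\partial^2f}{\partial s^2}\Bigr)\,d\rho\,d\nu=\int f\,\psi(u)\,d\nu+O(\epsilon^2),\end{aligned}$$
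because $\int_0^\infty\rho\,\eta_\epsilon''\,d\rho=1$. Differences of elements of $\mathcal C$ include all smooth functions on the unit sphere. So the mixed measures determine $\nu$, and hence $S_1$ on $\{\rho>0\}$. $\square$

## 3. The canonical current and the proof of Theorem A

Let $\mathcal P$ be the set of closed positive currents $S$ of bidimension $(k,k)$ on $X(\mathbb C)$ with $\int S\wedge c_1(\overline L)^k=1$. It is weakly compact. By the mixed measures of $S\in\mathcal P$ we mean those of its restriction to $G(\mathbb C)$. There we have $c_1(\overline L)=\omega+dd^c\max(0,x_1,\dots,x_r)$, so $S\wedge c_1(\overline L)^k$ is a sum of integral mixed measures.

**Lemma 3.1.** *Let $S,S'\in\mathcal P$ have the same integral mixed measures. Suppose that these are multiples of $\mu$, and that $S\wedge c_1(\overline L)^k=\mu$ on $G(\mathbb C)$. Then $S=S'$.*

*Proof.* By continuity, all the mixed measures of $S$ and $S'$ agree and are supported on $G_0$. So $S=S'$ on $G(\mathbb C)$, by Theorem 2.2.

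By the Skoda–El Mir theorem [De, Chapter III], $S$ is the sum of two closed positive currents, carried by $G(\mathbb C)$ and by its complement. The first has degree at least $1$. So the second has degree $0$ and vanishes. The same holds for $S'$. $\square$

For a cycle $Y$, let $p_Y(\alpha,\pmb\psi)$ be the total mass of the integral mixed measure $[Y](\alpha,\pmb\psi)$. This number is the pairing of the homology class of $Y$ with $\alpha$ and the first Chern classes of the bundles $M_U$ attached to $\pmb\psi$.

**Proposition 3.2.** *The limit $Y^{\rm can}$ exists on $X(\mathbb C)$, and its integral mixed measures are $p_Y(\alpha,\pmb\psi)\,\mu$. It is invariant under $G_0$ and depends only on the numbers $p_Y(\alpha,\pmb\psi)$.*

*Proof.* The map $\varphi$ has degree $4^n$. We have $\varphi^*\alpha=4^{k-i}\alpha$ for $\alpha$ of type $(k-i,k-i)$, and $\psi\circ\varphi=4\psi$. Hence $S_m=4^{-m(n-k)}(\varphi^m)^*[Y]$ has degree $\deg Y$, and
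$$S_m(\alpha,\pmb\psi)=4^{-mn}(\varphi^m)^*\bigl([Y](\alpha,\pmb\psi)\bigr).$$
For $f\in C_c(G(\mathbb C))$ and $p\in G(\mathbb C)$, the average of $f$ over $\varphi^{-m}(p)$ tends to $\int f\,d\mu$. By dominated convergence, $S_m(\alpha,\pmb\psi)\to p_Y(\alpha,\pmb\psi)\,\mu$.

Thus all limit points of $S_m/\deg Y$ in $\mathcal P$ have the same integral mixed measures, and they coincide by Lemma 3.1. The last two assertions also follow from Lemma 3.1. $\square$

*Proof of Theorem A.* By compactness, we may assume that $[Y_j]/\deg Y_j\to S$ and $Y_j^{\rm can}/\deg Y_j\to S'$ in $\mathcal P$. Let $f$ be a test function on $G(\mathbb C)$. Theorem 1.3, applied to $f-\int f\,d\mu$, gives
$$\frac1{\deg Y_j}\Bigl(\int f\,d\bigl([Y_j](\alpha,\pmb\psi)\bigr)-p_{Y_j}(\alpha,\pmb\psi)\int f\,d\mu\Bigr)\longrightarrow0 .$$
By Proposition 3.2 and the continuity of mixed measures, $S$ and $S'$ have the same integral mixed measures. These are multiples of $\mu$, and $S\wedge c_1(\overline L)^k=\mu$ on $G(\mathbb C)$. Lemma 3.1 gives $S=S'$. $\square$

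**Corollary 3.3.** *The limits of the currents $[Y_j]/\deg Y_j$, over all sequences as in Theorem A, are exactly the elements of the closure of*
$$\{\,Y^{\rm can}/\deg Y : Y\text{ is a }k\text{-cycle on }G\,\}.$$
*For $r=0$, they are the harmonic forms of degree one whose classes lie in the closed cone spanned by effective $k$-cycles over $K$.*

*Proof.* One inclusion is Theorem A. Conversely, let $V_j^{\rm can}/\deg V_j\to S$. Enumerate the proper closed subsets of $X$ over $K$ as $Z_1,Z_2,\dots$.

Since $\varphi^*\overline L=4\overline L$, we have $\hat h(\varphi^*V)=\hat h(V)/4$. Choose $m_j$ such that $W_j=(\varphi^{m_j})^*V_j$ has height at most $1/j$. Torsion points are Zariski dense, so there is a torsion point $\zeta_j$ such that no geometric component of the translate of $W_j$ by $\zeta_j$ lies in $Z_1\cup\dots\cup Z_j$.

Let $Y_j$ be the sum of the Galois conjugates of this translate. The sequence $\{Y_j\}$ is generic, and $\hat h(Y_j)\le1/j$. By Proposition 3.2, $Y_j^{\rm can}/\deg Y_j=V_j^{\rm can}/\deg V_j$. So $[Y_j]/\deg Y_j\to S$ by Theorem A. $\square$

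**Corollary 3.4.** *Let $\overline L'=\overline L+\overline{\mathcal O}(u)$ be semipositive, with $u$ continuous on $X(\mathbb C)$. For $\{Y_j\}$ as in Theorem A,*
$$\overline L'^{\,k+1}\cdot Y_j=\sum_{i=0}^k\int u\,Y_j^{\rm can}\wedge c_1(\overline L')^i\wedge c_1(\overline L)^{k-i}+o(\deg Y_j).$$

*Proof.* With $[Y_j]$ in place of $Y_j^{\rm can}$, the sum equals $\overline L'^{\,k+1}\cdot Y_j-\overline L^{k+1}\cdot Y_j$. Apply Theorem A and the continuity of Bedford–Taylor products on the compact set $\mathcal P$. $\square$

The same argument applies when the metric is changed at several archimedean places, one place at a time. For example, the Fubini–Study height of a generic small subvariety of a torus is determined by its tropicalization, up to $o(\deg)$.

## 4. The effective estimate

**Lemma 4.1.** *There is a constant $C$ such that every $k$-cycle $Y$ satisfies*
$$M([Y])\le C\deg Y,\qquad H([Y])\le C\,\hat h(Y)\deg Y.$$

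*Proof.* Let $U_m$ be the set of points of $\mathbb Z^r$ of norm at most $m$. Put $\psi_m=\psi_{U_m}/m$ and $\overline N_m=\overline L_A+\frac1m\overline M_{U_m}$. Then $\psi_m\ge0$, and $\psi_m\to\rho$ locally uniformly. By Lemma 1.1(2), the bundles $\frac1m\overline M_{U_m}$ and $\overline N_m$ are $c$-dominated (as $\mathbb Q$-line bundles) with $c$ independent of $m$.

The monomial $t^0$ is a small section of $\overline M_{U_m}$ without zeros on $G$, and its norm at $\sigma$ is $e^{-m\psi_m}$. Fact (a) and Lemma 1.1(1) give
$$\int[Y]\wedge(\omega+dd^c\psi_m)^k\le c^k\deg Y,$$
$$\int\psi_m\,[Y]\wedge(\omega+dd^c\psi_m)^k\le\tfrac1m\overline M_{U_m}\cdot\overline N_m^k\cdot Y\le c^{k+1}\,\hat h(Y)\deg Y .$$
Let $m\to\infty$, and use the lower semicontinuity of mass under weak convergence. $\square$

*Proof of Theorem B.* We may assume that $\Phi$ is a monomial of weight $(a,b)$ whose coefficient depends only on $x$. A current of type $(k,k)$ has the same value on $\Phi$ and on its image under the complex structure, which is a monomial of weight $(b,a)$. So we may assume that $a\le b$.

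The form $d\Phi$ is a sum of monomials of weight $(a,b+1)$. By (2.1.2), (2.1.3) and Lemmas 2.1 and 4.1, for $R\ge1$,
$$\Bigl|R\frac d{dR}\langle[Y],\Phi_R\rangle\Bigr|\le C\,R^{-1/2}\deg Y\cdot\hat h(Y)^{1/2}.$$
Integrating against $dR/R$, we find that $\lim_{R\to\infty}\langle[Y],\Phi_R\rangle$ exists and differs from $\langle[Y],\Phi\rangle$ by at most $2C\deg Y\cdot\hat h(Y)^{1/2}$. It remains to see that this limit is $\langle Y^{\rm can},\Phi\rangle$.

If $a<b$, the limit is zero by Lemma 2.1 and (2.1.2). The number $\langle Y^{\rm can},\Phi\rangle$ is also zero, by Step 1 in the proof of Theorem 2.2.

If $a=b$ and $R=4^m$, then $(\varphi^m)^*\Phi_R=R^k\Phi$. Hence
$$\langle[Y],\Phi_{4^m}\rangle=4^{-m(n-k)}\langle(\varphi^m)^*[Y],\Phi\rangle,$$
which tends to $\langle Y^{\rm can},\Phi\rangle$. $\square$

## References

[Au] P. Autissier, *Équidistribution des sous-variétés de petite hauteur*, J. Théor. Nombres Bordeaux 18 (2006).

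[Ba] F. Babaee, *Dynamical tropicalisation*, J. Geom. Anal. 33 (2023).

[BI] M. Baker and S. Ih, *Equidistribution of small subvarieties of an abelian variety*, New York J. Math. 10 (2004).

[Bi] Y. Bilu, *Limit distribution of small points on algebraic tori*, Duke Math. J. 89 (1997).

[CL] A. Chambert-Loir, *Points de petite hauteur sur les variétés semi-abéliennes*, Ann. Sci. École Norm. Sup. 33 (2000).

[CT] A. Chambert-Loir and A. Thuillier, *Mesures de Mahler et équidistribution logarithmique*, Ann. Inst. Fourier 59 (2009).

[De] J.-P. Demailly, *Complex analytic and differential geometry*, online book.

[dJ] R. de Jong, *Néron–Tate heights of cycles on Jacobians*, J. Algebraic Geom. 27 (2018).

[GM] R. Gualdi and C. Martínez, *Higher dimensional essential minima and equidistribution of cycles*, arXiv:2001.11468.

[Kü] L. Kühne, *Points of small height on semiabelian varieties*, J. Eur. Math. Soc. 24 (2022).

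[La] A. Lagerberg, *Super currents and tropical geometry*, Math. Z. 270 (2012).

[Mo1] A. Moriwaki, *Continuity of volumes on arithmetic varieties*, J. Algebraic Geom. 18 (2009).

[Mo2] A. Moriwaki, *Continuous extension of arithmetic volumes*, Int. Math. Res. Not. (2009).

[SUZ] L. Szpiro, E. Ullmo and S. Zhang, *Équirépartition des petits points*, Invent. Math. 127 (1997).

[Ul] E. Ullmo, *Positivité et discrétion des points algébriques des courbes*, Ann. of Math. 147 (1998).

[We] H. Weyl, *The classical groups*, Princeton University Press, 1939.

[Wi] R. Wilms, *Degeneration of Riemann theta functions and of the Zhang–Kawazumi invariant with applications to a uniform Bogomolov conjecture*, preprint, 2021.

[Yu] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).

[YZ] X. Yuan and S. Zhang, *Adelic line bundles on quasi-projective varieties*, Annals of Mathematics Studies, Princeton University Press, 2026.

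[Zh1] S. Zhang, *Small points and adelic metrics*, J. Algebraic Geom. 4 (1995).

[Zh2] S. Zhang, *Equidistribution of small points on abelian varieties*, Ann. of Math. 147 (1998).

[Zh3] S. Zhang, *Gross–Schoen cycles and dualising sheaves*, Invent. Math. 179 (2010).
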